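# Representation dimension of group algebras: twice the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic $p\ge 2r$, the group algebra of an elementary abelian $p$-group of rank $r$ has representation dimension exactly $2r$. The best previous lower bound was $r+1$. For every prime $p$, a block whose defect group has $p$-rank $r\geq 1$ has representation dimension and Loewy length greater than $2r(1-1/p)$. We also determine the representation dimension for all abelian $p$-groups of rank two, and for families of truncated polynomial algebras, symmetric groups and Hecke algebras.

## 1. Introduction

Throughout, $k$ is an algebraically closed field. The representation dimension $\operatorname{repdim}A$ of a finite-dimensional algebra is the least global dimension of $\operatorname{End}_A(M)$, where $M$ is a finitely generated generator-cogenerator.

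For selfinjective $A$, write $\operatorname{stdim}A$ for the Rouquier dimension of $\underline{\operatorname{mod}}A$. This is the least $d$ such that $\underline{\operatorname{mod}}A=\langle G\rangle_{d+1}$ for some $G$. Here $\langle G\rangle_{d+1}$ consists of the objects obtained from $G$ by sums, summands, shifts and at most $d$ cones. If $A$ is not semisimple, then by Rouquier [R1] and Auslander [Au]

$$\operatorname{stdim}A+2\le \operatorname{repdim}A\le \operatorname{LL}(A),\tag{1}$$

where $\operatorname{LL}$ denotes Loewy length.

### Previous results

Auslander intended the representation dimension to measure how far an algebra is from finite representation type. Assem, Skowroński and Trepode [AST] showed that it equals three for selfinjective algebras of Euclidean type, in support of the conjecture that it is at most three for all tame algebras. A recent preprint [CCWX] gives a proof of that conjecture. Few exact values are known for wild algebras, where the basic test case is $kC_p^r$ in characteristic $p$.

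* Rouquier [R1] proved that $\operatorname{repdim}kC_2^r=r+1$.
* Oppermann [O1] proved the lower bound $r+1$ for every block whose defect group has $p$-rank $r$. This settled Benson's conjecture that such a block has Loewy length greater than $r$. The bound was extended to algebras with finitely generated cohomology in [Be, BIKO]. For an artinian complete intersection of codimension $n$ it gives $n+1$.
* Truncated polynomial algebras in $n$ variables, and their quantum analogues, have representation dimension at most $2n$ [Xi, BO].
* Holm and Hu [HH] proved that $k[x,y]/(x^2,y^b)$ has representation dimension three for $b\ge2$.
* Bergh and Erdmann [BE] obtained the bounds $m+1$ and $2m$ for the algebras in Corollary E below.

Thus $\operatorname{repdim}kC_p^r$ was known to lie between $r+1$ and $2r$. To my knowledge, the exact value was not known for any noncyclic abelian $p$-group with $p$ odd.

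### New results

**Theorem A.** Let $A=k[x_1,\dots,x_n]/(x_1^{a_1},\dots,x_n^{a_n})$, with $n\ge1$ and all $a_i\ge2$, in any characteristic.

1. If $\sum_i 1/a_i\le 1/2$, then $\operatorname{stdim}A=2n-2$ and $\operatorname{repdim}A=2n$.
2. If all $a_i$ equal $a$, then $\operatorname{stdim}A\ge\lfloor 2n(1-1/a)\rfloor-1$.

In particular, **$\operatorname{repdim}kC_p^r=2r$ whenever $\operatorname{char}k=p\ge 2r$.**

The lower bound in part 1 holds for much more general relations.

**Theorem B.** Let $f_1,\dots,f_n$ generate an $(x_1,\dots,x_n)$-primary ideal of $k[x_1,\dots,x_n]$, and let $A$ be the quotient. Suppose that, for some positive integer weights $w_i$ on the variables, every monomial of every $f_j$ has weight at least $2\sum_i w_i$. Then $\operatorname{stdim}A\ge 2n-2$ and $\operatorname{repdim}A\ge2n$.

**Theorem C.** Let $\operatorname{char}k=p$, and let $B$ be a block of a finite group whose defect group $D$ has $p$-rank $r\ge1$. Then

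$$\operatorname{LL}(B)\ge\operatorname{repdim}B\ge\lfloor 2r(1-1/p)\rfloor+1 .$$

If $D$ is abelian and all its nontrivial cyclic factors have order at least $2r$, then $\operatorname{stdim}B=2r-2$.

The lower bound for $\operatorname{repdim}B$ is attained when $p=2$ and when $p\ge2r$. For odd $p$, the principal block of the direct power $\mathfrak S_p^{\,r}$ has Loewy length $2r+1$. So for $p\ge 2r$ the bound on Loewy length is within one of the best possible.

**Theorem D.** Let $\operatorname{char}k=p$, and let $1<a\le b$ be powers of $p$. Then

$$\operatorname{repdim}k(C_a\times C_b)=\begin{cases}3&\text{if } a=2 \text{ or } a=b=3,\\ 4&\text{otherwise.}\end{cases}$$

For $p=3$ and $r=3,4,6$, the algebra $kC_3^r$ has representation dimension $5,6,9$, respectively.

**Corollary E.**

1. If $\operatorname{char}k=p$ and $m=\lfloor n/p\rfloor$ satisfies $1\le m\le p/2$, then $\operatorname{repdim}k\mathfrak S_n=2m$.
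2. If $\operatorname{char}k=0$, $q$ is a primitive $\ell$-th root of unity, and $m=\lfloor n/\ell\rfloor$ satisfies $1\le m\le \ell/2$, then the Hecke algebra $\mathcal H_q(\mathfrak S_n)$ has representation dimension $2m$.

### Method

There are two established sources of lower bounds: families of modules [R1, KK, O2] and Koszul objects on cohomology operators [Be, BIKO]. We show that their contributions add, provided the product of the deformation classes of the family survives over the ring of operators (Section 3). We then verify this condition with an explicit linear functional on a cochain complex (Section 4). Section 6 constructs an Auslander generator for $k[x,y]/(x^3,y^3)$.

## 2. Preliminaries

We use four standard facts.

**(F1) Ghost lemma** [R2, Lemma 4.11]. Let $F_0\to\dots\to F_l$ be natural transformations of cohomological functors on a triangulated category, each vanishing on all shifts of $G$. Then their composite vanishes on $\langle G\rangle_l$.

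**(F2)** [R2, Lemma 3.4]. If every object of $\mathcal T'$ is a summand of an object in the image of a triangle functor $\mathcal T\to\mathcal T'$, then $\dim\mathcal T'\le\dim\mathcal T$.

**(F3) Generic freeness** [Ei, Theorem 14.4]. Let $R$ be a noetherian domain and $W$ a finitely generated module over a finitely generated commutative $R$-algebra. Then $W_g$ is free over $R_g$ for some nonzero $g\in R$.

**(F4)** [Xi]. We have $\operatorname{repdim}(A\otimes A')\le\operatorname{repdim}A+\operatorname{repdim}A'$.

Also, for selfinjective $A$, the stable category is the quotient of $D^b(\operatorname{mod}A)$ by the perfect complexes [Ri1].

### A complex computing Ext

Until the end of Section 4, let $Q=k[x_1,\dots,x_n]$ and $A=Q/(f_1,\dots,f_n)$, where the ideal is $(x_1,\dots,x_n)$-primary. Then $A$ is a local selfinjective algebra. Choose polynomials $f_{ji}$ with

$$f_j(x')-f_j(x'')=\sum_i f_{ji}(x',x'')\,(x_i'-x_i'').\tag{2}$$

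Tate's construction [Ta, Theorem 4] gives a free resolution of $A$ over $A\otimes A$. It has exterior variables $e_i$ of degree one and divided power variables $T_j$ of degree two, with $\partial e_i=x_i'-x_i''$ and $\partial T_j=\sum_i f_{ji}e_i$.

The commuting chain maps $\chi_j=\partial/\partial T_j$ define Hochschild classes of degree two. Hence $H=k[\chi_1,\dots,\chi_n]$ acts centrally on $D^b(\operatorname{mod}A)$.

It follows that, for any $A$-modules $Y,Z$, the $H$-module $\operatorname{Ext}^*_A(Y,Z)$ is the cohomology of

$$\operatorname{Hom}_k(Y,Z)\otimes\Lambda(\xi_1,\dots,\xi_n)\otimes H\tag{3}$$

with differential $d_0+d_1$, where

$$d_0=\sum_i(x_i'-x_i'')\,\xi_i\wedge(-),\qquad d_1=\sum_{i,j}\chi_j\,f_{ji}(x',x'')\,\iota_i .$$

Here $\xi_i$ has degree one and $\iota_i=\partial/\partial\xi_i$. The operator $x_i'$ acts through $Z$, and $x_i''$ acts through $Y$. In particular, $\operatorname{Ext}^*_A(Y,Z)$ is finitely generated over $H$ when $Y$ and $Z$ are finite-dimensional.

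Setting all $\chi_j=0$ gives the Koszul complex $(\operatorname{End}_k(X)\otimes\Lambda,d_0)$ for $\operatorname{Ext}^*_Q(X,X)$. This induces the restriction map $\operatorname{Ext}^*_A(X,X)\to\operatorname{Ext}^*_Q(X,X)$, which is a ring homomorphism.

In the Koszul complex, the evident product induces the Yoneda product up to sign. A first-order deformation $x_i\mapsto x_i+\delta b_i$ of $X$, with $\delta^2=0$, has extension class $\pm\sum_i b_i\xi_i$.

## 3. Adding the two lower bounds

Let $R=k[t_1,\dots,t_d]$, and let $L$ be an $A\otimes R$-module that is free of finite rank over $R$. For $\tau\in k^d$, let $L_\tau$ be its fibre at $\tau$.

Consider the map $R\to k[\delta]/(\delta^2)$ sending $t_i$ to $\tau_i+\delta$ and every other $t_j$ to $\tau_j$. Base change along it gives a self-extension of $L_\tau$. Denote its class by $\kappa_i\in\operatorname{Ext}^1_A(L_\tau,L_\tau)$, and put $\kappa=\kappa_1\cdots\kappa_d$. For $d=0$, $\kappa$ is the identity.

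**Definition.** We call $L$ a *$(d,c)$-family* if there is a subring $S\subseteq H$, generated by $c$ of the variables $\chi_j$, with the following property. For every $\tau\in(k^\times)^d$ there is an $S$-linear map

$$\varphi:\operatorname{Ext}^*_A(L_\tau,L_\tau)\to S\qquad\text{with }\varphi(\kappa)\ne0 .$$

**Proposition 3.1.** If $A$ has a $(d,c)$-family with $c\ge1$, then $\operatorname{stdim}A\ge d+c-1$.

*Proof.* Fix a finite-dimensional module $G$. We construct an object outside $\langle G\rangle_{d+c-1}$. For $Y,Z\in D^b(\operatorname{mod}A)$, write $E(Y,Z)=\bigoplus_i\operatorname{Hom}(Y,Z[i])$.

*Step 1: choosing a fibre.* By (3), $\operatorname{Ext}_A^*(G,L)$ is finitely generated over $H\otimes R$. By (F3), there is $0\ne g\in R$ such that $\operatorname{Ext}^*_A(G,L_g)$ is free over $R_g$. Choose $\tau\in(k^\times)^d$ with $g(\tau)\ne0$, and put $X=L_\tau$.

Both $L_g$ and $\operatorname{Ext}^*_A(G,L_g)$ are free over $R_g$. So each $t_j-\tau_j$ acts injectively on them modulo the preceding such elements. The long exact sequences give, by induction on $j$,

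$$\operatorname{Ext}^*_A\big(G,\,L_g/(t_i-\tau_i)_{i\le j}\big)=\operatorname{Ext}^*_A(G,L_g)/(t_i-\tau_i)_{i\le j}.$$

Thus $\operatorname{Ext}^*_A(G,L_g)\to E(G,X)$ is onto. The map $L_g\to X$ factors through the middle term of each extension $\kappa_i$. Therefore composition with $\kappa_i$ is zero on $E(G,X)$.

*Step 2: choosing a prime.* Write $S=k[z_1,\dots,z_c]$, where the $z_j$ are the chosen variables. Apply (F3) to the $S$-algebra $H$. There is $0\ne h\in S$ such that $E(G,X)_h$ and $E(X,X)_h$ are free over $S_h$.

Choose $\lambda\in k^c$ at which $z_1\,h\,\varphi(\kappa)$ does not vanish. Put

$$y_j=\lambda_1z_j-\lambda_jz_1\quad(2\le j\le c),\qquad \mathfrak p=(y_2,\dots,y_c).$$

The $y_j$ are independent linear forms vanishing at $\lambda$. Hence $\mathfrak p$ is a prime of $S$ containing none of $z_1$, $h$, $\varphi(\kappa)$. Below, localization at $\mathfrak p$ is ordinary, ungraded localization.

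*Step 3: Koszul objects.* Put $K_1=X$, and for $2\le j\le c$ choose triangles

$$K_j\xrightarrow{\ \pi_j\ }K_{j-1}\xrightarrow{\ y_j\ }K_{j-1}[2]\longrightarrow K_j[1].$$

We claim that $E(G,K_j)_{\mathfrak p}$ and $E(K_j,X)_{\mathfrak p}$ are free over $S_{\mathfrak p}/(y_2,\dots,y_j)$. This holds for $j=1$ by Step 2. If it holds for $j-1$, then $y_j$ acts injectively on both modules, and the long exact sequences show the following.

* The map $\pi_j$ induces zero on $E(G,-)_{\mathfrak p}$, and $E(G,K_j)_{\mathfrak p}\cong E(G,K_{j-1})_{\mathfrak p}/(y_j)$.
* Composition with $\pi_j$ identifies $E(K_{j-1},X)_{\mathfrak p}/(y_j)$ with $E(K_j,X)_{\mathfrak p}$.

This proves the claim. It also shows that composition with $\pi=\pi_2\cdots\pi_c$ gives an isomorphism

$$E(X,X)_{\mathfrak p}/\mathfrak pE(X,X)_{\mathfrak p}\cong E(K_c,X)_{\mathfrak p}.$$

Since $\varphi(\kappa)\notin\mathfrak p$, the class of $\kappa$ on the left is nonzero. So $\kappa\pi\ne0$ on the right.

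*Step 4: the ghost lemma.* If $Y$ is perfect, then $E(Y,Z)$ is bounded in degree, so it is killed by a power of $z_1\notin\mathfrak p$. The functors $E(-,Z)_{\mathfrak p}$ therefore descend to cohomological functors on $\underline{\operatorname{mod}}A$.

Consider the $d+c-1$ maps

$$K_c\to\cdots\to K_1=X\to X[1]\to\cdots\to X[d]$$

given by the $\pi_j$ and the $\kappa_i$. By Steps 1 and 3, each induces a natural transformation of these functors that vanishes on all shifts of $G$. The composite sends the identity of $K_c$ to $\pm\kappa\pi\neq0$. By (F1), $K_c\notin\langle G\rangle_{d+c-1}$. ∎

**Lemma 3.2.** If $A'$ has a $(d',c')$-family and $A''$ has a $(d'',c'')$-family, then $A'\otimes A''$ has a $(d'+d'',c'+c'')$-family.

*Proof.* Take the tensor product of the families over $k$. The Künneth isomorphism identifies the Ext algebra of a fibre with the graded tensor product of the two Ext algebras. By (3), it respects the operators $\chi_j$. The deformation classes are $\kappa_i'\otimes1$ and $1\otimes\kappa_j''$, so their product is $\pm\kappa'\otimes\kappa''$. Now use $\varphi'\otimes\varphi''$. ∎

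## 4. The main computation

**Proposition 4.1.**

1. Under the hypothesis of Theorem B, $A$ has an $(n-1,n)$-family.
2. If $f_j=x_j^a$ for all $j$, and $a\ge n$, then $A$ has an $(n-1,n-1)$-family.

*Proof.* In case 2, take all $w_i=1$. In case 1, divide the weights by their greatest common divisor, which preserves the hypothesis. After renumbering the variables we may then assume that **$w_1\ne0$ in $k$**.

Put $N=\sum_i w_i$, $R=k[t_2,\dots,t_n]$ and $t_1=1$. Let

$$L=R[s]/(s^N),\qquad x_i\text{ acting as multiplication by }t_is^{w_i}.$$

In both cases every monomial of $f_j$ has weight at least $N$. So $L$ is an $A\otimes R$-module.

Fix a point $\tau$, with $\tau_1=1$, and let $X=L_\tau=k[s]/(s^N)$. Let $u$ and $v$ be the operators of left and right multiplication by $s$ on $\operatorname{End}_k(X)$. They commute and satisfy $u^N=v^N=0$. In the complex (3) for $Y=Z=X$ we have $x_i'=\tau_iu^{w_i}$ and $x_i''=\tau_iv^{w_i}$.

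Define

$$\eta_i=\tau_i\,\frac{u^{w_i}-v^{w_i}}{u-v}\in k[u,v],\qquad \eta=\sum_i\eta_i\xi_i .$$

Then $d_0=(u-v)\,\eta\wedge(-)$.

Choose a linear form $e:\operatorname{End}_k(X)\to k$ with $e(s^{N-1})=1$, and extend it $H$-linearly. Define an $H$-linear map $\Phi$ from the complex (3) to $H$ by

$$\Phi(\omega)=e\big(\text{coefficient of }\xi_1\cdots\xi_n\text{ in }\eta\wedge\omega\big).$$

It vanishes outside exterior degree $n-1$.

*Values on coboundaries.* Since $\eta\wedge\eta=0$, we have $\Phi d_0=0$.

The map $\Phi d_1$ vanishes outside exterior degree $n$. Put $F_j(s)=f_j(\tau_1s^{w_1},\dots,\tau_ns^{w_n})\in k[s]$. Substituting into (2) and dividing by $u-v$ in the polynomial ring $k[u,v]$ gives

$$\sum_i f_{ji}\,\eta_i=\frac{F_j(u)-F_j(v)}{u-v}.$$

For $\omega=b\,\xi_1\cdots\xi_n$ with $b\in\operatorname{End}_k(X)$, we have $\eta\wedge\iota_i\omega=\eta_i\omega$. Hence

$$\Phi(d_1\omega)=\sum_j\chi_j\;e\!\left(\frac{F_j(u)-F_j(v)}{u-v}\,b\right).\tag{4}$$

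In case 1, $F_j$ is divisible by $s^{2N}$. Every monomial of the difference quotient then has degree at least $2N-1$, so it is divisible by $u^N$ or $v^N$. Thus (4) vanishes, and $\Phi$ induces a map $\varphi:\operatorname{Ext}^*_A(X,X)\to S$ with $S=H$.

In case 2, $F_j=\tau_j^as^a$, so (4) is a scalar multiple of $\sum_j\tau_j^a\chi_j$. Since $\tau_1=1$, the subring $S=k[\chi_2,\dots,\chi_n]$ maps isomorphically onto $H/(\sum_j\tau_j^a\chi_j)$. Again $\Phi$ induces an $S$-linear map $\varphi:\operatorname{Ext}^*_A(X,X)\to S$.

*Value on $\kappa=\kappa_2\cdots\kappa_n$.* Let $\omega$ be a cocycle of degree $n-1$ representing $\kappa$. Its terms involving some $\chi_j$ have exterior degree at most $n-3$, so $\Phi$ kills them.

The remaining part of $\omega$ represents the restriction of $\kappa$ to $Q$. Over $Q$, the class $\kappa_i$ is represented by $\pm s^{w_i}\xi_i$. So this remaining part equals

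$$\pm s^{N-w_1}\xi_2\cdots\xi_n$$

modulo the image of $d_0$. Since $u$ and $v$ agree on powers of $s$,

$$\varphi(\kappa)=\pm e(\eta_1s^{N-w_1})=\pm e(w_1s^{N-1})=\pm w_1\ne0.\qquad∎$$

## 5. Proofs of the main results

**Proof of Theorem B.** Combine Propositions 3.1 and 4.1(1) with (1). ∎

**Proof of Theorem A.** For part 1, put $\Pi=a_1\cdots a_n$ and $w_i=\Pi/a_i$. Each relation has weight $\Pi\ge2\sum_i w_i$, so Theorem B gives $\operatorname{stdim}A\ge2n-2$. Each $k[x]/(x^{a_i})$ has finite representation type, hence representation dimension two [Au]. So (F4) gives $\operatorname{repdim}A\le 2n$, and (1) forces both equalities.

For part 2, write $n=ma+b$ with $0\le b<a$. Split the variables into $m$ groups of size $a$ and, if $b>0$, one group of size $b$. Apply Proposition 4.1 with all weights equal to one.

* Each group of size $a$ has a family with $d+c=2a-2$.
* If $0<b\le a/2$, the last group has a family with $d+c=2b-1$.
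* If $b>a/2$, the last group has a family with $d+c=2b-2$.

In every case $c\geq1$. By Lemma 3.2, $A$ has a family with

$$d+c=2n-\lceil 2n/a\rceil=\lfloor2n(1-1/a)\rfloor .$$

Now apply Proposition 3.1. The last assertion follows because $kC_p^r\cong k[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$ in characteristic $p$. ∎

**Proof of Theorem C.** Restriction and induction between $B$ and $kD$ are exact and preserve projectives. Every module on either side is a summand of the image of a module on the other. Hence $\operatorname{stdim}B=\operatorname{stdim}kD$ by (F2), as observed in [R1, R2].

Choose $E\cong C_p^r$ in $D$. Every $kE$-module is a summand of a restricted $kD$-module, so $\operatorname{stdim}kD\ge\operatorname{stdim}kE$. The inequalities now follow from Theorem A(2) and (1). The last assertion is Theorem A(1) applied to $kD$. ∎

**Proof of Corollary E.** Bergh and Erdmann [BE, Theorems 4.3 and 4.4] prove the upper bound $2m$ for non-semisimple $\mathcal H_q(\mathfrak S_n)$ in characteristic zero, and for $k\mathfrak S_n$ when $p\le n<p^2$. This covers both cases.

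In part 1, the Sylow subgroup is $C_p^m$, and restriction gives $\operatorname{stdim}k\mathfrak S_n\ge\operatorname{stdim}kC_p^m=2m-2$.

In part 2, $\mathcal H_q(\mathfrak S_n)$ is free over its parabolic subalgebra $\mathcal H_q(\mathfrak S_\ell)^{\otimes m}$ and contains it as a bimodule summand. By (F2),

$$\operatorname{stdim}\mathcal H_q(\mathfrak S_n)\ge\operatorname{stdim}B_0^{\otimes m},$$

where $B_0$ is the principal block of $\mathcal H_q(\mathfrak S_\ell)$. This block is a Brauer tree algebra with $\ell-1$ edges and multiplicity one [Ge]. By [Ri1], it is derived equivalent to the Brauer star algebra $k[x]/(x^\ell)\rtimes C_{\ell-1}$.

Derived equivalences pass to tensor products [Ri2], and they induce stable equivalences of selfinjective algebras [Ri1]. Restricting from the resulting skew group algebra, we obtain from (F2)

$$\operatorname{stdim}B_0^{\otimes m}\ge\operatorname{stdim}k[x_1,\dots,x_m]/(x_1^\ell,\dots,x_m^\ell)=2m-2.$$

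In both parts, (1) finishes the proof. ∎

**Proof of Theorem D.** Unless $a=2$ or $a=b=3$, we have $1/a+1/b\le1/2$, and Theorem A(1) gives the value four. The case $a=2$ is [HH]. The case $a=b=3$ is Proposition 6.1 below.

That proposition, (F4) and Theorem C give

$$\lfloor4r/3\rfloor+1\le\operatorname{repdim}kC_3^r\le\lceil3r/2\rceil .$$

The two bounds agree for $r=3,4,6$. ∎

## 6. The algebra $k[x,y]/(x^3,y^3)$

**Proposition 6.1.** In any characteristic, $A=k[x,y]/(x^3,y^3)$ has representation dimension three.

The lower bound follows from Theorem A(2). We construct a generator-cogenerator $M$ with $\operatorname{gl.dim}\operatorname{End}(M)\le3$. The notation of this section is independent of the earlier ones.

### The generator

Let $\mathfrak m$ be the radical of $A$. The radical layers have dimensions $1,2,3,2,1$, and $\operatorname{ann}\mathfrak m^i=\mathfrak m^{5-i}$. Exponents on $\mathfrak m$ denote powers of the ideal; exponents on other modules denote direct sums.

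Consider the eleven modules

$$A_i=A/\mathfrak m^i\ (1\le i\le5),\quad \mathfrak m,\quad \mathfrak m^2,\quad I=\mathfrak m^3,\quad P=\mathfrak m/\mathfrak m^3,\quad J=\mathfrak m^2/\mathfrak m^4,\quad T=\mathfrak m/\mathfrak m^4 .$$

Thus $A_1=k$ and $A_5=A$. The formula $(a,b)\mapsto xa+yb$ defines surjections

$$\mu:T^2\to\mathfrak m^2,\qquad \nu:I^2\to\mathfrak m^4\cong k.$$

The twelfth module is

$$N=\mu^{-1}(I)=Au+J^2,\qquad u=(y,-x).$$

The submodule $J^2$ is the annihilator of $\mathfrak m^2$ in $N$, and has codimension one. Let $M$ be the direct sum of these twelve modules. We record three facts.

**(a)** Nonsimple indecomposable modules killed by $\mathfrak m^2$ correspond to Kronecker modules. Put $J'=\ker(\mu|_{J^2})$. Inspection of bases shows that $A_2,P,J',J,I$ are the indecomposables with dimension vectors $(1,2),(2,3),(4,3),(3,2),(2,1)$, and that $\ker\nu\cong J$.

By the Kronecker classification, a map from a later member of this list to an earlier one has image in the socle. Each endomorphism of a member is a scalar plus a map into the socle. The class $\operatorname{add}(k\oplus A_2\oplus P)$ is closed under submodules.

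**(b)** We have $\mathfrak m^2N=\mathfrak m^2u$ and

$$N/\mathfrak m^2N\cong A_2\oplus I\oplus k^2 .$$

The first summand is generated by $u$, the second by $(xy,0)$ and $(0,xy)$, and the third by $(x^2,0)$ and $(0,y^2)$. The projection to $I$ is $\mu$. Call the other projections $\rho:N\to A_2$ and $\epsilon_1,\epsilon_2:N\to k$.

For each of the other eleven modules $U$, the quotient $U/\mathfrak m^2U$ is one of $k,A_2,P,J,I$. So these modules are indecomposable. If $N$ were decomposable, it would have a nonzero summand killed by $\mathfrak m^2$. That would be a summand of both $J^2$ and $N/\mathfrak m^2N$, which is impossible.

**(c)** Every map from $A_2$, $P$ or $J$ to $I$ factors through $\mu|_{J^2}$. Every map from $A_2$, $P$, $J$ or $I$ to $k$ factors through $\nu$.

Indeed, since $A$ is selfinjective, a map $\mathfrak m^i/\mathfrak m^{i+2}\to\mathfrak m^j$ with $j>i$ is multiplication by some $c\in\mathfrak m^{j-i}$. Write $c=xc_1+yc_2$ with $c_1,c_2\in\mathfrak m^{j-i-1}$. Then $(c_1,c_2)$ is the required lift.

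### Small maps

Let $U$ and $Y$ range over the twelve modules. Put $Y_0=\mathfrak mY$ for $Y\ne N$, and $N_0=J^2$. Each $Y_0$ lies in $\operatorname{add}M$.

Call a map to $Y$ *small* if its image lies in $Y_0$. By (a) and (b), every noninvertible endomorphism of $Y$ is small. For the targets in the following table, a nonsmall map $U\to Y$ with $U\neq Y$ can occur only as listed.

| $Y$ | possible $U$ |
|---|---|
| $A_i$, $i\ge3$ | $A_j$, $j>i$ |
| $A_2$ | $A_3,A_4,A_5,N$ |
| $\mathfrak m$ | $A_4,A_5$ |
| $N$ | $A_3,A_4,A_5$ |
| $T$ | $A_3,A_4,A_5,N,\mathfrak m$ |
| $\mathfrak m^2$ | $A_3,A_4,A_5,N,\mathfrak m,T$ |

For the first two rows, a surjection $U\to A_i$ makes $A_i$ a summand of $U/\mathfrak m^iU$. A nonsmall map requires $\mathfrak m^3U\ne0$ in the third row, and $\mathfrak m^2U\ne0$ in the last three.

Two further exclusions are needed. First, a map $\mathfrak m^2\to T$ induces a map $J\to P$, so it is small by (a). Hence maps $\mathfrak m^2\to N$ are small too. Second, a map from $\mathfrak m$ or $T$ to $T^2$ has the form $z\mapsto(\alpha z,\beta z)$ on tops, again by (a). Its image on tops lies in the line spanned by $u$ only if $\alpha=\beta=0$. So maps from $\mathfrak m$ or $T$ to $N$ are small. This proves the table.

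**(d)** For $Y=A_2$, $T$ or $\mathfrak m^2$, every map $N\to Y$ sends $J^2$ into $Y_0$. So modulo small maps it is determined by the image of $u$ in $Y/Y_0$. For $Y=A_2$ and $Y=T$, every image occurs: use $\rho$ and the two coordinate projections $N\to T$.

### Resolving the simple modules

We use the following observation repeatedly. Let $V_0\subseteq V$ be modules and let $f:Z\to V$ be a map. A map to $V$ factors through $Z\oplus V_0\to V$ exactly when it factors through $f$ modulo $V_0$. The kernel of $Z\oplus V_0\to V$ is isomorphic to $f^{-1}(V_0)$.

For each $Y$, choose $f:Z\to Y$ as follows. Here "can" is the canonical projection and $h=\dim\operatorname{Hom}(P,J)$.

| $Y$ | $Z$ | $f$ | $f^{-1}(Y_0)$ |
|---|---|---|---|
| $A_5$ | $0$ | $0$ | $0$ |
| $A_4$ | $A_5$ | can | $\mathfrak m$ |
| $A_3$ | $A_4$ | can | $T$ |
| $A_2$ | $N$ | $\rho$ | $J^2$ |
| $\mathfrak m$ | $A_4^2$ | $(x,y)$ | $T^2$ |
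| $N$ | $A_3$ | $1\mapsto u$ | $P$ |
| $\mathfrak m^2$ | $T^2$ | $\mu$ | $N$ |
| $T$ | $\mathfrak m\oplus N^2$ | can, the two coordinate projections | $K_T$ |
| $P$ | $T\oplus A_2^2$ | can, $(x,y)$ | $K_P$ |
| $J$ | $\mathfrak m^2\oplus P^h$ | can, a basis of $\operatorname{Hom}(P,J)$ | $K_J$ |
| $I$ | $N$ | $\mu$ | $K_I$ |
| $k$ | $I^2\oplus N^2$ | $\nu,\epsilon_1,\epsilon_2$ | $K_k$ |

Every nonisomorphism $U\to Y$ factors through $f$ modulo $Y_0$. For the first eight rows, this follows from the preceding table, (a) and (d). In the row for $\mathfrak m^2$ we also use that maps from $\mathfrak m$ or $T$ are multiplications by elements of $\mathfrak m$, so they factor through $\mu$. For the last four rows, factor the map through $U/\mathfrak m^2U$ and apply (a)–(c) to its summands.

Write $K=f^{-1}(Y_0)$. The simple $\operatorname{End}(M)$-module $S_Y$ therefore fits into an exact sequence

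$$0\to\operatorname{Hom}(M,K)\to\operatorname{Hom}(M,Z\oplus Y_0)\to\operatorname{Hom}(M,Y)\to S_Y\to0 .$$

In the first seven rows, $K\in\operatorname{add}M$. For each of the other five kernels, we give a right $\operatorname{add}M$-approximation whose kernel lies in $\operatorname{add}M$.

**The kernel $K_T$.** Put $V_0=\mathfrak m^2\oplus J^4$, so that $K_T/V_0\cong k^2$. A map $U\to K_T$ not landing in $V_0$ has nonsmall components to both $\mathfrak m$ and $N$. Hence $U$ is $A_4$ or $A_5$. Choose a map $A_4^2\to K_T$ that is onto modulo $V_0$. Then $A_4^2\oplus V_0\to K_T$ is an approximation with kernel $T^2$.

**The kernel $K_P$.** Put $V_0=J\oplus k^4$, so that $K_P/V_0\cong k^2$. A map not landing in $V_0$ has nonsmall components to both $T$ and $A_2$. Hence $U$ is $A_3$, $A_4$, $A_5$ or $N$. By (d), there is a map $N^2\to K_P$ inducing an isomorphism $N^2/J^4\cong K_P/V_0$, and all these maps factor through it modulo $V_0$. The approximation $N^2\oplus V_0\to K_P$ has kernel $J^4$.

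**The kernel $K_J$.** Put $V_0=I\oplus\ker(P^h\to J/\mathfrak mJ)$, which lies in $\operatorname{add}M$ by (a). The first projection identifies $K_J/V_0$ with $\mathfrak m^2/I$.

The first component of a map $U\to K_J$ is never an isomorphism. Indeed, for $U=\mathfrak m^2$ the components to $P$ are small by (a), which forces the first component to be small. So the first component always factors through $\mu$ modulo $I$.

Moreover, $\mu$ lifts to a map $T^2\to K_J$, because $T^2\to\mathfrak m^2\to J$ factors through $P^2$, hence through $P^h$. The resulting approximation $T^2\oplus V_0\to K_J$ has kernel $N$.

**The kernel $K_I$.** The socle of $N$ maps onto the socle of $I$. So $K_I\cong k\oplus\ker\mu$, where $\ker\mu=Au+J'$.

A map $U\to\ker\mu$ not landing in $J'$ is a nonsmall, nonsurjective map to $N$. So $U$ is $A_3$, $A_4$ or $A_5$.

Let $W\to J'$ be a right $\operatorname{add}(k\oplus A_2\oplus P)$-approximation. By (a) and (b), it is also an $\operatorname{add}M$-approximation. Thus $A_3\oplus W\to\ker\mu$, with $1\mapsto u$, is an approximation. Its kernel is a submodule of $P\oplus W$, so it lies in $\operatorname{add}M$ by (a).

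**The kernel $K_k$.** Put $V_0=K_k\cap(I^2\oplus J^4)$. By (c), $V_0\cong\ker\nu\oplus J^4\cong J^5$. Also $K_k/V_0\cong k^2$.

We claim that every map $N\to K_k$ lands in $V_0$. Its two components in $\operatorname{End}(N)$ are scalars $b_1,b_2$ plus maps into $J^2$. By (c), it follows that $b_1\epsilon_1+b_2\epsilon_2$ factors through $\nu$. A map that factors through $\nu$ kills the summand $k^2$ of $N/\mathfrak m^2N$. Hence $b_1=b_2=0$, which proves the claim.

So only maps from $A_3$, $A_4$ and $A_5$ can fail to land in $V_0$. Choose a map $A_3^2\to K_k$ that is onto modulo $V_0$. Then $A_3^2\oplus V_0\to K_k$ is an approximation with kernel $P^2$.

In every case $\operatorname{Hom}(M,K)$ has projective dimension at most one. Every simple $\operatorname{End}(M)$-module therefore has projective dimension at most three. This proves Proposition 6.1. ∎

## 7. What remains open

The formula

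$$\operatorname{repdim}kC_p^r=\lfloor2r(1-1/p)\rfloor+1$$

now holds for $p=2$, for $p\ge2r$, and for $p=3$ with $r\in\{2,3,4,6\}$. In the other cases we have proved only the inequality $\ge$. The case of smallest rank left open is $C_5^3$, where the value is five or six.

For general blocks with abelian defect group, Theorem C determines the stable dimension in the stated range. It gives only a lower bound for their representation dimension.

## References

[AST] I. Assem, A. Skowroński, S. Trepode, *The representation dimension of a selfinjective algebra of Euclidean type*, arXiv:1510.06443.

[Au] M. Auslander, *Representation dimension of Artin algebras*, Queen Mary College Mathematics Notes, 1971.

[Be] P. A. Bergh, *Representation dimension and finitely generated cohomology*, arXiv:0711.2794.

[BE] P. A. Bergh, K. Erdmann, *The representation dimension of Hecke algebras and symmetric groups*, arXiv:1011.3740.

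[BIKO] P. A. Bergh, S. B. Iyengar, H. Krause, S. Oppermann, *Dimensions of triangulated categories via Koszul objects*, arXiv:0802.0952.

[BO] P. A. Bergh, S. Oppermann, *The representation dimension of quantum complete intersections*, arXiv:0710.2606.

[CCWX] L. Chen, Z. Chen, Y. Wen, W. Xia, *Auslander–Reiten translation and the representation dimension of tame algebras*, arXiv:2611.41684.

[Ei] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[Ge] M. Geck, *Brauer trees of Hecke algebras*, Comm. Algebra 20 (1992).

[HH] T. Holm, W. Hu, *The representation dimension of $k[x,y]/(x^2,y^n)$*, J. Algebra 301 (2006); see also arXiv:math/0505477.

[KK] H. Krause, D. Kussin, *Rouquier's theorem on representation dimension*, Contemp. Math. 406 (2006).

[O1] S. Oppermann, *A lower bound for the representation dimension of $kC_p^n$*, Math. Z. 256 (2007), 481–490.

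[O2] S. Oppermann, *Lower bounds for Auslander's representation dimension*, Duke Math. J. 148 (2009).

[Ri1] J. Rickard, *Derived categories and stable equivalence*, J. Pure Appl. Algebra 61 (1989).

[Ri2] J. Rickard, *Derived equivalences as derived functors*, J. London Math. Soc. 43 (1991).

[R1] R. Rouquier, *Representation dimension of exterior algebras*, Invent. Math. 165 (2006), 357–367.

[R2] R. Rouquier, *Dimensions of triangulated categories*, J. K-Theory 1 (2008); arXiv:math/0310134.

[Ta] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).

[Xi] C. Xi, *On the representation dimension of finite dimensional algebras*, J. Algebra 226 (2000).
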